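# Boundary control of isentropic gas dynamics for large data. A nudging approach based on the kinetic formulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The boundary control of canals and gas pipes is well understood for flows that are smooth or have small total variation. We remove these restrictions for the one-dimensional isentropic Euler system with $1<\gamma\le 3$, which includes the Saint-Venant system on a flat bottom. As in the kinetic observer of Boulanger, Moireau, Perthame and Sainte-Marie, we relax the kinetic density towards a reference density. Here the relaxation acts outside the domain, with infinite gain, and yields an absorbing boundary condition. We first prove that, under this condition, every bounded entropy solution converges to a subsonic target at a doubly exponential rate. Shocks and vacuum are allowed, and the constants do not depend on the initial state. An explicit solution shows that this order of decay is optimal. We then prove global exact controllability. Every bounded state can be steered to any constant state, in a time depending only on the target, and to vacuum in an arbitrarily short time.

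## 1. Introduction

Regulating a canal or a gas pipe from its two ends is the model problem in the control of hyperbolic systems [4]. Stabilization asks for a boundary law under which the flow returns to a prescribed state. Exact controllability asks that this state be reached in finite time. Both questions become difficult far from the target, where strong shocks form and dry areas may be present. The general existence theory then provides only bounded entropy solutions, with no bound on their total variation and no uniqueness theorem.

The existing results fall into two groups. The first concerns classical solutions close to steady states and goes back to Greenberg and Li [20]. It includes weighted Lyapunov functions [12], finite-time stabilization by absorbing conditions [23, 28], and slow transfers between distant steady states [21]. The second group treats entropy solutions by front tracking. Bressan and Coclite [8] obtained doubly exponential stabilization for a general class of systems, and showed that exact controllability can fail. Glass proved that it holds for the isentropic Euler system with $1<\gamma\le3$ [17], and later studied the non-isentropic system [18]. One-sided controls and feedback laws are considered in [3, 13]. All the results of this second group require initial data of small total variation.

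Large data have been treated for scalar laws [2, 15, 27] and Temple systems [1]. For gas dynamics, the long-time results with large data address other situations: periodic solutions, without a rate [10], friction acting on the whole domain [26], or attracting regions for solutions built by a particular scheme [29]. To our knowledge, boundary stabilization and exact controllability for large entropy solutions have remained open. We solve both problems for the system

$$
\partial_t\rho+\partial_x(\rho u)=0,\qquad \partial_t(\rho u)+\partial_x(\rho u^2+p)=0,\qquad 0<x<1, \tag{1.1}
$$

where

$$
p=\frac{\theta^2}{\gamma}\rho^\gamma,\qquad \theta=\frac{\gamma-1}{2}\in(0,1].
$$

Other lengths and other constants in the pressure reduce to this case by scaling. The Saint-Venant system is the case $\gamma=2$, with $\rho$ equal to $4g$ times the water depth.

Let us explain the obstacle. The classical Lyapunov function measures the two Riemann invariants with opposite exponential weights. It is not made of convex entropies, so nothing controls its variation at a strong shock. The relative energy does behave well at shocks, but it does not separate the waves moving left from those moving right, and its monotonicity gives no rate.

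Our starting point is the method introduced for state estimation by Boulanger, Moireau, Perthame and Sainte-Marie [7]. They insert the correction $\lambda(\text{data}-\text{model})$ in a kinetic equation instead of the macroscopic one. The correction is then compatible with the entropy inequality, and the error can be studied as a transported density. Nudging has since been analyzed for smooth barotropic flows; see [9] for a recent account. We apply the idea of [7] to control. The datum is the kinetic density $\bar\chi$ of the target, and the correction acts in a zone $\omega$ outside the canal:

$$
\partial_t\chi+\partial_x(\sigma\chi)=\text{collisions}+\lambda\mathbf 1_\omega(\bar\chi-\chi). \tag{1.2}
$$

We use the kinetic formulation of Lions, Perthame and Tadmor [25], so that a whole family of entropy inequalities survives the correction.

The transport velocity $\sigma$ in (1.2) depends on the solution, but its sign can be determined where it matters. Particles whose velocity lies outside the support of $\bar\chi$ leave the canal in a time independent of their size. After that time $\chi\le\bar\chi$, and only a deficit of particles remains. This deficit splits into two nonnegative densities travelling in opposite directions. Their interaction yields doubly exponential decay.

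Section 2 constructs the feedback and the closed-loop solutions. Section 3 proves stabilization and the optimality of its order. Section 4 deduces exact controllability, and Section 5 discusses the limits of the method.

In what follows, a bar or a star marks a quantity evaluated at the constant state $\bar U$ or $U^*$. We write $r_+=\max(r,0)$ for real numbers $r$.

## 2. Kinetic feedback on the isentropic gas system

### 2.1. Kinetic formulation

Write $U=(\rho,m)$, $m=\rho u$, and $F(U)=(m,\rho u^2+p)$. The sound speed, the Riemann invariants and the wave speeds are

$$
c=\theta\rho^\theta,\qquad z=u-\rho^\theta,\qquad w=u+\rho^\theta,\qquad a_\pm=u\pm c .
$$

For $k_1<k_2$ we call *triangle* the compact convex set

$$
\Delta[k_1,k_2]=\{\rho\ge0,\ \ k_1\rho+\rho^{1+\theta}\le m\le k_2\rho-\rho^{1+\theta}\}.
$$

It consists of the vacuum and the states with $k_1\le z<w\le k_2$. A function $U$ is called *bounded* if it takes its values in some triangle, that is, if $\rho$ and $u$ are bounded.

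Let $\nu=(1-\theta)/(2\theta)\ge0$, and let $\chi_1(y)=c_\nu(1-y^2)^\nu$ be normalized as a probability density on $(-1,1)$. The kinetic density and the transport velocity are

$$
\chi(U,\xi)=c_\nu\big((w-\xi)(\xi-z)\big)^\nu\,\mathbf 1_{z<\xi<w},\qquad \sigma(U,\xi)=\theta\xi+(1-\theta)u,
$$

with $\chi=0$ at vacuum. For $\gamma=2$, $\chi$ is the semicircular equilibrium used in [7]. To a function $\psi\in C^1(\mathbb R)$ we associate

$$
\eta_\psi(U)=\int\psi\chi\,d\xi=\rho\int_{-1}^1\psi(u+\rho^\theta y)\chi_1(y)\,dy,
\qquad
q_\psi(U)=\int\sigma\psi\chi\,d\xi. \tag{2.1}
$$

These functions are continuous on triangles and satisfy $\nabla q_\psi=\nabla\eta_\psi F'$ for $\rho>0$. Moreover, $\eta_\psi$ is convex when $\psi$ is convex [25]. The choices $\psi=1,\xi,\xi^2/2$ give mass, momentum and energy.

**Definition 2.1.** Let $I$ be an open interval. A bounded function $U$ is an *entropy solution* in $I$ with datum $U_0$ if

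$$
\iint\big(\eta_\psi(U)\partial_t\varphi+q_\psi(U)\partial_x\varphi\big)\,dx\,dt+\int\eta_\psi(U_0)\varphi(0,x)\,dx\ge0 \tag{2.2}
$$

for all convex $\psi\in C^1$ and all nonnegative $\varphi\in C_c^1([0,\infty)\times I)$.

Affine functions $\psi$ give (1.1). In kinetic form, the inequalities read $\partial_t\chi+\partial_x(\sigma\chi)=-\partial_\xi^2\mu$ with $\mu\ge0$.

We always use the representative of $U$ that is weakly continuous in time. Since $\eta_\psi$ is convex, weak lower semicontinuity allows (2.2) to be stopped at any time $t$, with right-hand side $\int\eta_\psi(U(t))\varphi(t)\,dx$. Solutions can therefore be restarted at any time and concatenated.

We rely on the following theorem of Lions, Perthame, Souganidis and Tadmor [24, 25], which extends the work of DiPerna [14].

**Theorem 2.2.** *Let $\Delta$ be a triangle.*

1. *Every measurable $U_0:\mathbb R\to\Delta$ is the datum of an entropy solution in $\mathbb R$ with values in $\Delta$.*
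2. *Every sequence of entropy solutions in $I$ with values in $\Delta$ has a subsequence converging almost everywhere.*

The second statement is usually written for $I=\mathbb R$. Its proof, by compensated compactness, is local.

We also need two classical facts about shocks. For positive densities set

$$
H(\rho_1,\rho_2)=\big[(p(\rho_2)-p(\rho_1))(\rho_1^{-1}-\rho_2^{-1})\big]^{1/2}.
$$

Two distinct states satisfying

$$
u_l-u_r=H(\rho_l,\rho_r) \tag{2.3}
$$

form an admissible shock, of speed $S=u_r-\rho_lH/(\rho_r-\rho_l)$. It is a 1-shock if $\rho_r>\rho_l$ and a 2-shock otherwise. It satisfies all the inequalities (2.2). Indeed, along the 1-shock curve $U(r)$ issued from $U_l$, parametrized by density, the speed $S(r)$ decreases. Lax's identity [22] then gives

$$
[q_\psi]-S[\eta_\psi]=\int_{\rho_l}^{\rho_r}S'(r)\Big(\eta_\psi(U_l)-\eta_\psi(U(r))-\nabla\eta_\psi(U(r))\cdot(U_l-U(r))\Big)dr\le0,
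$$

and 2-shocks are symmetric.

Second, applying Lagrange's identity to the functions $c(r)$ and $1/r$ gives

$$
H(\rho_1,\rho_2)^2-(\rho_2^\theta-\rho_1^\theta)^2=\frac12\int_{\rho_1}^{\rho_2}\!\!\int_{\rho_1}^{\rho_2}\Big(\frac{rc(r)-r'c(r')}{rr'}\Big)^2dr\,dr'. \tag{2.4}
$$

This quantity is comparable to $(\rho_2-\rho_1)^4$ when both densities lie in a compact subset of $(0,\infty)$.

### 2.2. Kinetic level nudging outside the domain

Fix a reference state $\bar U$ with $\bar\rho>0$. For convex $\psi\in C^1$, define the relative pair

$$
\begin{aligned}
e_\psi(U)&=\eta_\psi(U)-\eta_\psi(\bar U)-\nabla\eta_\psi(\bar U)\cdot(U-\bar U)\ge0,\\
j_\psi(U)&=q_\psi(U)-q_\psi(\bar U)-\nabla\eta_\psi(\bar U)\cdot(F(U)-F(\bar U)).
\end{aligned}
$$

Multiplying (1.2) by $\psi(\xi)-\nabla\eta_\psi(\bar U)\cdot(1,\xi)$ and integrating in $\xi$ gives

$$
\partial_te_\psi+\partial_xj_\psi\le-\lambda\mathbf 1_\omega e_\psi .
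$$

One correction thus damps all the relative entropies at once. Taking $\omega=\mathbb R\setminus[0,1]$ and $\lambda\to\infty$ motivates the following definition.

**Definition 2.3.** A *closed-loop solution* with reference $\bar U$ is an entropy solution in $(0,1)$ which, once extended by $\bar U$ outside $(0,1)$, satisfies

$$
\partial_te_\psi(U)+\partial_xj_\psi(U)\le0\qquad\text{on }[0,\infty)\times\mathbb R \tag{2.5}
$$

for every convex $\psi\in C^1$. The initial datum is included as in (2.2).

**Remark 2.4.** When $U$ has traces, (2.5) adds to (2.2) the conditions

$$
j_\psi(U(t,0+))\le0\le j_\psi(U(t,1-)).
$$

These are the entropy boundary inequalities of Dubois and LeFloch [16]. They hold in particular for the boundary conditions defined through Riemann problems. Berthelin and Bouchut [5] obtained solutions satisfying such inequalities from a BGK model. We give a short construction adapted to our setting. Neither traces nor uniqueness are used below.

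**Proposition 2.5.** *Suppose that $\bar U$ and the values of $U_0$ lie in a triangle $\Delta$. Then a closed-loop solution with datum $U_0$ exists, and every such solution takes its values in $\Delta$.*

*Proof of Proposition 2.5.* We apply the nudging with infinite gain at the times $t_k=k/n$. At each $t_k$, replace the state by $\bar U$ outside $(0,1)$. Then solve the Cauchy problem on $\mathbb R$ until $t_{k+1}$ by Theorem 2.2. Call the result $U^n$.

The function $U^n$ takes its values in $\Delta$ and is an entropy solution in $(0,1)$. Each replacement lowers $e_\psi$ pointwise, so $U^n$ satisfies (2.5).

For $\psi=\xi^2/2$, both $e_\psi$ and $j_\psi$ vanish to second order at $\bar U$. The function $e_\psi$ has a positive definite Hessian there and is positive elsewhere. Hence $|j_\psi|\le\Lambda e_\psi$ on $\Delta$ for some $\Lambda$. Integrating the entropy inequality over cones shows that $U^n=\bar U$ outside $[-\Lambda/n,1+\Lambda/n]$. By Theorem 2.2, a subsequence converges almost everywhere, and its limit is a closed-loop solution.

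For the last assertion, write $\Delta=\Delta[k_1,k_2]$ and take $\psi=(\xi-k_2)_+^2+(k_1-\xi)_+^2$. Then $e_\psi=\eta_\psi$ vanishes exactly on $\Delta$, and (2.5) gives $\int e_\psi(U(t))\,dx\le\int e_\psi(U_0)\,dx=0$. ∎

## 3. Stabilization of subsonic flows

### 3.1. Convergence result

In this section the target is subsonic:

$$
b:=\bar c-|\bar u|=\min(\bar a_+,-\bar a_-)>0 .
$$

We set $\bar\Delta=\Delta[\bar z,\bar w]$ and $T_0=6/(\theta^2b)$. Constants denoted by $C$ depend only on $\gamma$ and $\bar U$.

**Theorem 3.1.** *There are $C,\kappa>0$, depending only on $\gamma$ and $\bar U$, such that every closed-loop solution satisfies, for all $t\ge T_0$:*

1. *$U(t,x)\in\bar\Delta$ for almost every $x$;*
2. *$\|U(t)-\bar U\|_{L^1(0,1)}\le C\exp(-e^{\kappa t})$.*

**Remark 3.2.** Neither $T_0$ nor the constants depend on the size of the solution. Interpolation gives doubly exponential decay in every $L^s$, $s<\infty$. For small total variation, [8] obtains this order of decay in the stronger BV norm.

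**Remark 3.3.** If $\bar u=0$, one gate is enough. Suppose that $x=0$ is a wall, in the sense that the extension of $U$ by $(\rho,-m)(t,-x)$ is an entropy solution across $x=0$. With the absorbing condition at $x=1$, this extension is a closed-loop solution on $(-1,1)$, and the theorem applies after scaling.

We prove the two assertions in turn.

### 3.2. Exit of the fast particles

The next lemma uses the exponential weights of [12], with an exponent tending to infinity as in [15].

**Lemma 3.4.** *Let $e\ge0$ and $j$ be bounded and vanish for $x\notin[0,1]$. Assume that, for $t>t_0$,*

$$
\partial_te+\partial_xj\le0,\qquad j\ge\beta e,
$$

*with $\beta>0$. Then $e=0$ almost everywhere for $t>t_0+1/\beta$. The same holds if $j\le-\beta e$.*

*Proof of Lemma 3.4.* The weight $\varphi=\exp(n(\beta t-x))$ satisfies $e\,\partial_t\varphi+j\,\partial_x\varphi\le0$. Thus $\int e\varphi\,dx$ is essentially nonincreasing. For almost all $t_0<s<t$,

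$$
\int e(t,x)\,dx\le\|e\|_\infty\exp\big(n(1-\beta(t-s))\big).
$$

Let $n\to\infty$, with $s$ close to $t_0$. The other case follows by reflection. ∎

*Proof of Theorem 3.1, first assertion.* Put $\Delta_R=\Delta[\bar z-R,\bar w+R]$, and suppose that $U\in\Delta_R$ for $t>t_0$. For $r\ge0$ take

$$
\psi(\xi)=(\xi-\bar w-r)_+^2 .
$$

Since $\psi$ vanishes on $[\bar z,\bar w]$, we have $e_\psi=\eta_\psi$ and $j_\psi=q_\psi$.

Where $\psi\chi\ne0$, we have $\bar w+r<\xi<w$ and $z\ge\bar z-R$. In particular $u=(w+z)/2\ge(\xi+\bar z-R)/2$. Since $\theta\le1$, it follows that

$$
\sigma\ge\frac{1+\theta}{2}\,\xi+\frac{1-\theta}{2}(\bar z-R)\ge\beta(r,R):=b+\frac{1+\theta}{2}\,r-\frac{1-\theta}{2}\,R . \tag{3.1}
$$

Here we used $\bar a_+=\frac{1+\theta}2\bar w+\frac{1-\theta}2\bar z\ge b$. Therefore $j_\psi\ge\beta e_\psi$ by (2.1). In the same way, $\psi=(\bar z-r-\xi)_+^2$ satisfies $j_\psi\le-\beta e_\psi$.

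If $\beta(r,R)>0$, Lemma 3.4 applies to both entropies and gives

$$
U\in\Delta_r\qquad\text{for }t>t_0+1/\beta(r,R).
$$

We use this in two ways.

- If $R>b$, choose $r=(1-\theta/2)R$. Then $\beta\ge\theta(3-\theta)R/4\ge\theta R/2$, so the step takes a time at most $2/(\theta R)$.
- If $R\le b$, choose $r=0$. Then $\beta\ge b/2$, so the step takes a time at most $2/b$.

The solution initially lies in some $\Delta_{R_0}$. Repeat the first step while $R>b$. Summing the durations backwards from the last of these steps, their total is at most

$$
\frac{2}{\theta b}\sum_{k\ge0}(1-\theta/2)^k=\frac4{\theta^2b},
$$

whatever the value of $R_0$. One step of the second kind then gives $U\in\bar\Delta$ almost everywhere for $t>T_0$. Since $\bar\Delta$ is closed and convex, weak continuity extends this to every $t\ge T_0$. ∎

### 3.3. Decay of the deficit

Set $d=\bar\rho-\rho$ and $v=u-\bar u$, and define

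$$
D_\pm=\bar c\,d\mp\rho v,\qquad
N=\rho v^2+p-\bar p+\bar c^2d,\qquad
J_\pm=\bar a_\pm D_\pm\mp N . \tag{3.2}
$$

The functions $D_\pm$ are affine in $U$, and $J_\pm$ are their fluxes in (1.1).

On $\bar\Delta$ we have $d\ge0$. For $\rho>0$, concavity of $\rho^\theta$ also gives

$$
|v|\le\bar\rho^\theta-\rho^\theta\le\min(\theta\rho^{\theta-1},\bar\rho^{\theta-1})\,d .
$$

In particular $\rho|v|\le\bar cd$. Since $p$ is convex and $p'(\bar\rho)=\bar c^2$, we obtain on $\bar\Delta$

$$
D_\pm\ge0,\qquad D_++D_-=2\bar c\,d,\qquad 0\le N\le Cd^2,\qquad |U-\bar U|\le Cd. \tag{3.3}
$$

The densities $D_\pm$ are conserved inside the canal. We show that the boundary cannot create them.

**Lemma 3.5.** *A closed-loop solution, extended by $\bar U$, satisfies*

$$
\partial_tD_\pm+\partial_xJ_\pm\le0\qquad\text{in }\mathcal D'((T_0,\infty)\times\mathbb R). \tag{3.4}
$$

*Proof of Lemma 3.5.* We concentrate $\psi$ at the edge of the support of $\bar\chi$. Take $\psi=A_\delta(\xi-\bar w+\delta)_+^2$, with $A_\delta>0$ chosen so that

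$$
\int_{-1}^1\psi'(\bar u+\bar\rho^\theta y)\chi_1(y)\,dy=1 .
$$

Differentiating (2.1), with $\psi$ and $\psi'$ evaluated at $\bar u+\bar\rho^\theta y$, gives

$$
\partial_m\eta_\psi(\bar U)=1,\qquad
\partial_\rho\eta_\psi(\bar U)=\int_{-1}^1\big(\psi+(\bar cy-\bar u)\psi'\big)\chi_1\,dy .
$$

In these integrals $0\le\psi\le\delta\psi'$, and only $y\ge1-\delta\bar\rho^{-\theta}$ contributes. Hence

$$
\nabla\eta_\psi(\bar U)=(\bar c-\bar u,1)+O(\delta),\qquad 0\le\eta_\psi(\bar U)\le\bar\rho\,\delta .
$$

For $U\in\bar\Delta$ we have $\chi(U,\cdot)\le\bar\chi$, because $\nu\ge0$. Therefore $\eta_\psi(U)$ and $q_\psi(U)$ are $O(\delta)$, uniformly on $\bar\Delta$. As $\delta\to0$, we obtain the uniform limits

$$
e_\psi\to-(\bar c-\bar u,1)\cdot(U-\bar U)=D_+,\qquad
j_\psi\to-(\bar c-\bar u,1)\cdot(F(U)-F(\bar U))=J_+ .
$$

Passing to the limit in (2.5) proves the inequality for $D_+$. The one for $D_-$ follows from the symmetry $(x,u,\xi)\mapsto(1-x,-u,-\xi)$. ∎

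Define the missing mass

$$
\mathcal M(t)=\int_0^1d(t,x)\,dx .
$$

It is continuous. By (3.3) and (3.4), it is nonnegative and nonincreasing on $[T_0,\infty)$.

The transport in (3.4) is linear up to the quadratic term $N$. However, a small missing mass could still be concentrated on a thin set where $d$ is large. We control this with an interaction functional of the kind introduced by Bony [6]; see [19] for its use in conservation laws.

**Lemma 3.6.** *For every $s\ge T_0$,*

$$
\int_s^\infty\!\!\int_0^1d^4\,dx\,dt\le C\mathcal M(s)^2. \tag{3.5}
$$

*Proof of Lemma 3.6.* Mollify $D_\pm$ and $J_\pm$ in $(t,x)$. The mollified densities are nonnegative, have compact support in $x$, and satisfy (3.4) pointwise. For them, set

$$
\mathcal I(t)=\iint_{x<y}D_+(t,x)D_-(t,y)\,dx\,dy\ge0 .
$$

Using (3.4) in each factor and integrating by parts gives

$$
\mathcal I'(t)\le-\int(J_+D_--J_-D_+)\,dx .
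$$

We integrate in time from $s>T_0$ to any $t>s$, and remove the mollification. Since $\int D_+\,dx\int D_-\,dx\le\bar c^2\mathcal M^2$, we get

$$
\int_s^t\!\!\int_0^1(J_+D_--J_-D_+)\,dx\,dt'\le\bar c^2\mathcal M(s)^2 .
$$

By continuity this also holds for $s=T_0$.

From (3.2),

$$
J_+D_--J_-D_+=2\bar c\,(D_+D_--Nd)=2\bar c\,\big(d(\bar p-p)-\rho\bar\rho v^2\big).
$$

On $\bar\Delta$, the last parenthesis is at least

$$
G(\rho):=(\bar\rho-\rho)(\bar p-p)-\rho\bar\rho(\bar\rho^\theta-\rho^\theta)^2 .
$$

For $\rho>0$, the function $G$ equals $\rho\bar\rho$ times the quantity (2.4) at $(\rho,\bar\rho)$. It is therefore positive on $(0,\bar\rho)$ and comparable to $d^4$ near $\bar\rho$. It is also continuous at $0$, where $G(0)=\bar\rho\bar p>0$. Thus $d^4\le CG$ on $[0,\bar\rho]$, and (3.5) follows. ∎

*Proof of Theorem 3.1, second assertion.* Let $\tau=2/b$ and $s\ge T_0$. We test the inequality for $D_+$ with

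$$
\varphi(t,x)=\min\big(1,(\bar a_+(t-s)-x)_+\big).
$$

On $[0,1]$, this function equals $0$ at time $s$ and $1$ at time $s+\tau$. Moreover

$$
D_+\partial_t\varphi+J_+\partial_x\varphi=-N\partial_x\varphi\le N .
$$

Since $D_+$ is weakly continuous in time, we obtain

$$
\int_0^1D_+(s+\tau,x)\,dx\le\int_s^{s+\tau}\!\!\int_0^1N\,dx\,dt .
$$

The same bound holds for $D_-$. We add the two, and use (3.3), Hölder's inequality and (3.5). With all integrals over $(s,s+\tau)\times(0,1)$,

$$
\mathcal M(s+\tau)\le C\iint d^2\le C\Big(\iint d\Big)^{2/3}\Big(\iint d^4\Big)^{1/3}\le C_1\mathcal M(s)^{4/3}. \tag{3.6}
$$

It remains to start this recursion at a time independent of the solution. Monotonicity of $\mathcal M$, Jensen's inequality and (3.5) give

$$
(t-T_0)\mathcal M(t)^4\le C\mathcal M(T_0)^2\le C\bar\rho^2 .
$$

There is thus a time $T_1$, depending only on $\gamma$ and $\bar U$, such that $C_1^3\mathcal M(T_1)\le e^{-1}$. By (3.6), the numbers $y_n=C_1^3\mathcal M(T_1+n\tau)$ satisfy $y_{n+1}\le y_n^{4/3}$. Hence

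$$
y_n\le\exp\big(-(4/3)^n\big).
$$

By monotonicity of $\mathcal M$ and the last bound in (3.3), the assertion holds with $\kappa=\ln(4/3)/(2\tau)$ and a suitable $C$. ∎

### 3.4. Optimality of the order of decay

For small Lipschitz solutions, the absorbing law $w(t,0)=\bar w$, $z(t,1)=\bar z$ gives extinction in finite time [23, 28]. A single shock is enough to prevent this.

**Proposition 3.7.** *There are piecewise constant closed-loop solutions, arbitrarily close to $\bar U$, which satisfy $w(t,0+)=\bar w$, $z(t,1-)=\bar z$ and*

$$
\|U(t)-\bar U\|_{L^1(0,1)}\ge\exp(-Ke^{Kt})\qquad\text{for all }t\ge0,
$$

*with a constant $K$ depending on the solution.*

*Proof of Proposition 3.7.* For small $\alpha\ge0$, let $U_\pm(\alpha)$ be the state with $\rho^\theta=\bar\rho^\theta-\alpha$ and $u=\bar u\pm\alpha$. Thus $w=\bar w$ on $U_+$, and $z=\bar z$ on $U_-$.

The curve $U_+$ is an integral curve of the first family, along which $a_-$ increases with $\alpha$. For convex $\psi$, integration by parts along it gives

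$$
j_\psi(U_+(\alpha))=\int_0^\alpha a_-\,de_\psi=(a_-e_\psi)(U_+(\alpha))-\int_0^\alpha e_\psi\,da_-\le0,
$$

because $a_-<0$ for small $\alpha$. So $U_+(\alpha)$ is an admissible trace at $x=0$. Symmetrically, $U_-(\alpha)$ is an admissible trace at $x=1$.

By (2.3), a left state $U_+(\alpha)$ and a right state $U_-(\alpha')$ form an admissible shock when $\alpha+\alpha'=H(\rho_l,\rho_r)$. This condition is symmetric in $\alpha$ and $\alpha'$. By (2.4), $H-|\alpha-\alpha'|$ is comparable to $|\alpha-\alpha'|^3$. For small $\alpha>0$, the intermediate value theorem therefore gives a solution $\alpha'=\Phi(\alpha)\in(0,\alpha/2)$, and $\Phi(\alpha)$ is comparable to $\alpha^3$.

Choose a small $\alpha_0>0$, put $\alpha_{n+1}=\Phi(\alpha_n)$, and start from the constant state $U_+(\alpha_0)$. A 1-shock between $U_+(\alpha_0)$ and $U_-(\alpha_1)$ enters at $x=1$. When it reaches $x=0$, a 2-shock between $U_+(\alpha_2)$ and $U_-(\alpha_1)$ enters there, and so on. All the shocks and all the traces are admissible, so this is a closed-loop solution.

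The shock speeds are close to $\bar a_\pm$, so each crossing lasts at least $1/(4\bar c)$. During crossing number $n\geq 0$, the deficit $d$ is at least $\alpha_{n+1}/C$ throughout the canal. Finally, $\alpha_{n+1}\ge\alpha_n^3/C$ implies $\alpha_n\ge\exp(-K'3^n)$ for some $K'$. The lower bound follows. ∎

## 4. Exact controllability

### 4.1. Controllability result

As in [8, 17], we regard (1.1) as an underdetermined system. A state is reachable if some entropy solution in $(0,1)$ reaches it, and the controls are the boundary values of that solution.

**Theorem 4.1.** *Let $\bar U$ be any constant state with $\bar\rho>0$. There is a time $T^*$, depending only on $\gamma$ and $\bar U$, with the following property. For every bounded $U_0$ and every $T\ge T^*$, there is an entropy solution in $(0,1)$ such that*

$$
U(0)=U_0,\qquad U(T)=\bar U .
$$

*If the target is the vacuum, the conclusion holds for every $T>0$.*

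**Remark 4.2.** The target may be subsonic, sonic or supersonic. The control has three phases. It first drains the canal, then flushes it with a fast stream, and finally sends a single shock upstream. Passing through states far from the target is in the spirit of Coron's return method [11] and of the strong shocks used by Glass [17]. The first two phases work for every closed-loop solution.

### 4.2. Flushing by a fast stream

Let $U^*$ be a state with $\rho^*>0$, and denote by $(E,Q)$ the pair $(e_\psi,j_\psi)$ with reference $U^*$ and $\psi=\xi^2/2$. Let $h=c^2/(\gamma-1)$, so that $h'=c^2/\rho$. In this subsection put

$$
v=u-u^*,\qquad\Pi=\int_{\rho^*}^\rho(h(r)-h^*)\,dr=\rho\int_{\rho^*}^\rho\frac{p(r)-p^*}{r^2}\,dr .
$$

A direct computation gives $E=\frac12\rho v^2+\Pi$ and

$$
Q=uE+v(p-p^*)=\tfrac12\rho uv^2+u^*\Pi+\rho v(h-h^*). \tag{4.1}
$$

**Lemma 4.3.** *If $z^*>0$, there are $\varepsilon\in(0,w^*)$ and $\beta>0$ such that $Q\ge\beta E$ on $\Delta[-\varepsilon,w^*]$.*

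*Proof of Lemma 4.3.* We first show that $Q>0$ on $\Delta[0,w^*]\setminus\{U^*\}$. At vacuum, $Q=u^*p^*>0$. At the other states $u\ge\rho^\theta\ge c>0$, and we distinguish three cases.

*Case $\rho>\rho^*$.* For $r<\rho$ we have $r^{-2}>p'(r)/(\rho c)^2$. The second formula for $\Pi$ gives $\Pi>(p-p^*)^2/(2\rho c^2)$. Young's inequality yields $|v(p-p^*)|<cE$, and hence

$$
Q>(u-c)E\ge0 .
$$

*Case $\rho\le\rho^*$ and $v\ge0$.* On $[\rho,\rho^*]$ we have $h'\le(c^*)^2/\rho$. The first formula for $\Pi$ gives $\Pi\ge\rho(h^*-h)^2/(2(c^*)^2)$. Hence $|\rho v(h-h^*)|\le c^*E$, and

$$
Q\ge(u^*-c^*)E\ge z^*E>0 .
$$

*Case $\rho\le\rho^*$ and $v<0$.* The last term in (4.1) is nonnegative, so

$$
Q\ge\tfrac12\rho uv^2+u^*\Pi\ge uE>0 .
$$

These three bounds also show that $Q\ge\frac12z^*E$ near $U^*$. Away from $U^*$, the ratio $Q/E$ is continuous. Since the compact sets $\Delta[-\varepsilon,w^*]$ decrease to $\Delta[0,w^*]$ as $\varepsilon\to0$, this ratio has a positive lower bound on $\Delta[-\varepsilon,w^*]\setminus\{U^*\}$ for small $\varepsilon$. ∎

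*Proof of Theorem 4.1.* Suppose first that $\bar\rho>0$. By reflection we may assume $\bar u\le0$. Choose $0<\rho^*<\bar\rho$ and set

$$
u^*=\bar u+H(\rho^*,\bar\rho).
$$

Since $H(\rho^*,\bar\rho)\to\infty$ as $\rho^*\to0$, we can arrange that $z^*>0$. By (2.3), the left state $U^*$ and the right state $\bar U$ form an admissible shock of speed $S<\bar u\le0$. Let $\varepsilon$ and $\beta$ be given by Lemma 4.3. None of these choices involves $U_0$.

*Draining.* Take a closed-loop solution with datum $U_0$ and reference $(\varepsilon^{1/\theta},0)$, which exists by Proposition 2.5. This reference is subsonic, with $b=\theta\varepsilon$. By Theorem 3.1, the state lies in $\Delta[-\varepsilon,\varepsilon]$ at time $6/(\theta^3\varepsilon)$.

*Flushing.* Continue with a closed-loop solution with reference $U^*$. By Proposition 2.5, it stays in $\Delta[-\varepsilon,w^*]$, where $Q\ge\beta E$. Lemma 3.4 and weak continuity show that $U\equiv U^*$ after a further time $1/\beta$.

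*Return.* Let the shock between $U^*$ and $\bar U$ enter at $x=1$. After a further time $1/|S|$ it has left the canal, and $U\equiv\bar U$. We then keep this constant state.

The concatenation of the three phases is an entropy solution. This proves the first statement, with

$$
T^*=\frac6{\theta^3\varepsilon}+\frac1\beta+\frac1{|S|}.
$$

For the vacuum, take any $U^*$ with $\rho^*>0$ and $z^*>0$, and keep the first two phases. Replace the third by the rarefaction centred at $x=0$ and defined by

$$
z=z^*,\qquad a_+=x/t\qquad\text{for }z^*<x/t<a_+^*,
$$

with vacuum on its left and $U^*$ on its right. Here $t$ is counted from the start of this phase. The canal is empty at $t=1/z^*$. Thus every bounded state can be steered to vacuum in one fixed time.

Finally, for $\ell>0$ the transformation

$$
(\rho,u)(t,x)\longmapsto\big(\ell^{1/\theta}\rho,\ \ell u\big)(\ell t,x)
$$

preserves entropy solutions and maps the set of bounded data onto itself. It divides the control time by $\ell$, so that time can be made arbitrarily small. ∎

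## 5. Discussion

Relaxing the kinetic density towards the target damps all the relative entropies at once. We have used different members of this family for different tasks. Those supported beyond the target's velocity range remove the large part of the solution in a fixed time. Those concentrated at the edge of that range give two linear densities whose interaction controls the remainder. The energy then suffices to flush the canal with a fast stream. Since no wave is tracked individually, the size and the total variation of the data play no role.

Several questions are left open. The feedback theorem concerns subsonic targets, and it gives convergence in $L^s$ for finite $s$ only. The restriction $\gamma\le3$ enters through (3.1) and through the comparison $\chi\le\bar\chi$. We have not determined the minimal control time for a target of positive density. Finally, topography and friction modify the kinetic velocities inside the canal, so the shrinking triangles of Section 3.2 would have to be replaced by regions depending on $x$. This is the natural next step for applications to hydraulics.

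## References

1. F. Ancona and G. M. Coclite. On the attainable set for Temple class systems with boundary controls. *SIAM J. Control Optim.* 43, 2005.
2. F. Ancona and A. Marson. On the attainable set for scalar nonlinear conservation laws with boundary control. *SIAM J. Control Optim.* 36, 1998.
3. F. Ancona and A. Marson. Asymptotic stabilization of systems of conservation laws by controls acting at a single boundary point. *Contemp. Math.* 426, 2007.
4. G. Bastin and J.-M. Coron. *Stability and Boundary Stabilization of 1-D Hyperbolic Systems*. Birkhäuser, 2016.
5. F. Berthelin and F. Bouchut. Weak entropy boundary conditions for isentropic gas dynamics via kinetic relaxation. *J. Differential Equations* 185, 2002.
6. J.-M. Bony. Solutions globales bornées pour les modèles discrets de l'équation de Boltzmann, en dimension 1 d'espace. *Journées Équations aux Dérivées Partielles*, 1987.
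7. A.-C. Boulanger, P. Moireau, B. Perthame and J. Sainte-Marie. Data assimilation for hyperbolic conservation laws. A Luenberger observer approach based on a kinetic description. arXiv:1309.5613, 2013.
8. A. Bressan and G. M. Coclite. On the boundary control of systems of conservation laws. *SIAM J. Control Optim.* 41, 2002.
9. A. Chaumet and J. Giesselmann. Convergence analysis of a fully discrete observer for data assimilation of the barotropic Euler equations. arXiv:2603.10962, 2026.
10. G.-Q. Chen and H. Frid. Decay of entropy solutions of nonlinear conservation laws. *Arch. Ration. Mech. Anal.* 146, 1999.
11. J.-M. Coron. *Control and Nonlinearity*. American Mathematical Society, 2007.
12. J.-M. Coron, B. d'Andréa-Novel and G. Bastin. A strict Lyapunov function for boundary control of hyperbolic systems of conservation laws. *IEEE Trans. Automat. Control* 52, 2007.
13. J.-M. Coron, S. Ervedoza, S. S. Ghoshal, O. Glass and V. Perrollaz. Dissipative boundary conditions for 2×2 hyperbolic systems of conservation laws for entropy solutions in BV. *J. Differential Equations* 262, 2017.
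14. R. J. DiPerna. Convergence of the viscosity method for isentropic gas dynamics. *Comm. Math. Phys.* 91, 1983.
15. C. Donadello and V. Perrollaz. Exact controllability to trajectories for entropy solutions to scalar conservation laws in several space dimensions. *C. R. Math.* 357, 2019.
16. F. Dubois and P. LeFloch. Boundary conditions for nonlinear hyperbolic systems of conservation laws. *J. Differential Equations* 71, 1988.
17. O. Glass. On the controllability of the 1-D isentropic Euler equation. *J. Eur. Math. Soc.* 9, 2007.
18. O. Glass. On the controllability of the non-isentropic 1-D Euler equation. *J. Differential Equations* 257, 2014.
19. F. Golse and B. Perthame. Optimal regularizing effect for scalar conservation laws. *Rev. Mat. Iberoam.* 29, 2013.
20. J. M. Greenberg and T. T. Li. The effect of boundary damping for the quasilinear wave equation. *J. Differential Equations* 52, 1984.
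21. M. Gugat and G. Leugering. Global boundary controllability of the de St. Venant equations between steady states. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 20, 2003.
22. P. D. Lax. Shock waves and entropy. In *Contributions to Nonlinear Functional Analysis*. Academic Press, 1971.
23. G. Leugering and E. J. P. G. Schmidt. On the modelling and stabilization of flows in networks of open canals. *SIAM J. Control Optim.* 41, 2002.
24. P.-L. Lions, B. Perthame and P. E. Souganidis. Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates. *Comm. Pure Appl. Math.* 49, 1996.
25. P.-L. Lions, B. Perthame and E. Tadmor. Kinetic formulation of the isentropic gas dynamics and p-systems. *Comm. Math. Phys.* 163, 1994.
26. R. Pan and K. Zhao. Initial boundary value problem for compressible Euler equations with damping. *Indiana Univ. Math. J.* 57, 2008.
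27. V. Perrollaz. Asymptotic stabilization of entropy solutions to scalar conservation laws through a stationary feedback law. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 30, 2013.
28. V. Perrollaz and L. Rosier. Finite-time stabilization of 2×2 hyperbolic systems on tree-shaped networks. *SIAM J. Control Optim.* 52, 2014.
29. N. Tsuge. Decay of solutions of isentropic gas dynamics for large data. Preprint.
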